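\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Total curvature and the Euler characteristic]
{Total Curvature and the Euler Characteristic\\
in Every Even Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
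Let $(M^n,g)$ be a closed Riemannian manifold of even dimension.
We prove the sharp lower bound for the $L^{n/2}$ norm of its curvature
tensor in terms of the Euler characteristic. For $n\geq6$, equality
characterizes constant sectional curvature. In particular, the round
metric is an absolute minimizer on every even-dimensional sphere, and
Berger's best metric problem for this norm is solved on all closed
even-dimensional space forms. The bound and its equality case extend
to metric connections on bundles of rank $n$. The proof is pointwise
and rests on a sharp inequality for the top exterior power of a
four-form.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Let $M^n$ be a closed connected smooth manifold. For a Riemannian
metric $g$ on $M$, let $R_g$ be the curvature operator on
$\Lambda^2TM$, and let $|R_g|$ be its Hilbert--Schmidt norm. The
\emph{total curvature} of $g$ is the scale-invariant quantity
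\[
 \cR(g)=\int_M|R_g|^{n/2}\,dV_g.
\]
Berger proposed minimizing $\cR$ as a way to find the best metric on a
given manifold (see \cite[Chapter~11]{Ber03}). The problem is to
compute the infimum and to identify the metrics that attain it.

On an odd-dimensional sphere the infimum is zero, since shrinking the
Hopf fibers collapses the volume with bounded curvature. In even
dimensions the Gauss--Bonnet--Chern formula (see \cite{Che44}) gives
$\cR(g)\geq c_n|\chi(M)|$ for some $c_n>0$. For $n=2$ the best
constant is $2\pi$. For $n=4$ the integrand is a difference of two
squares whose sum is $|R_g|^2$, and one obtains the following
classical result (see \cite[Chapter~6]{Bes87}).

\begin{theorem}\label{thm:four}
Every metric on a closed four-manifold satisfies
$\cR(g)\geq8\pi^2|\chi(M)|$, and Einstein metrics attain equality.
\end{theorem}

For $n\geq6$ the integrand is a polynomial of degree $n/2\geq3$ in the
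curvature, and several of its four-dimensional properties fail (see
\cite{BP81}). Maity showed by a second variation argument that metrics
of nonzero constant curvature minimize $\cR$ locally (see
\cite{Mai14}). This leaves the most basic global case of Berger's
problem:

\begin{question}\label{q:berger}
Let $n\geq6$ be even. Does the round metric minimize $\cR$ among all
metrics on $S^n$? More generally, is every metric of constant
curvature on a closed $n$-manifold an absolute minimizer?
\end{question}

We answer Question~\ref{q:berger} affirmatively in every even
dimension and determine all the minimizers. One argument covers all
dimensions, and no assumption is made on the competing metric.

Throughout, we write
\[
 n=2m,\qquad N=\binom n2,\qquad \sigma_n=\Vol(S^n),
\]
where $S^n$ is the unit sphere. Our sign convention makes the
curvature operator of $S^n$ the identity, so that $|R|^2=N$ there.
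The Laplacian $\Delta$ is nonnegative.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be closed and connected, with $n$ even. Then
\begin{equation}\label{eq:main}
 \cR(g)\geq N^{n/4}\,\frac{\sigma_n}{2}\,|\chi(M)|.
\end{equation}
If $n\geq6$, equality holds exactly when $g$ has constant sectional
curvature.
\end{theorem}

H\"older's inequality extends the conclusion to larger exponents.

\begin{corollary}\label{cor:spaceform}
Let $(M^n,g_0)$ be a closed connected manifold of constant sectional
curvature, with $n\geq6$ even, and let $n/2\leq p\leq\infty$. Every
metric $g$ on $M$ with $\Vol(M,g)=\Vol(M,g_0)$ satisfies
\[
 \|R_g\|_{L^p(g)}\geq\|R_{g_0}\|_{L^p(g_0)},
\]
with equality only for metrics of constant curvature. In particular,
the minimizers of $\cR$ on $S^n$ are the round metrics.
\end{corollary}

The proof of \eqref{eq:main} does not use the first Bianchi identity,
so it also applies to connections. Let $E\to M$ be an oriented
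Euclidean vector bundle of rank $n$ over an oriented manifold, and let
$e(E)$ be its Euler number. We regard the curvature of a metric
connection $\nabla$ as a map
$F_\nabla\colon\Lambda^2TM\to\Lambda^2E$.

\begin{theorem}\label{thm:bundle}
Every metric connection on $E$ satisfies
\begin{equation}\label{eq:bundle}
 \int_M|F_\nabla|^{n/2}\,dV_g\geq N^{n/4}\,\frac{\sigma_n}{2}\,|e(E)|.
\end{equation}
Suppose that $n\geq6$ and $e(E)\ne0$. Then equality holds exactly when
$g$ is conformal to a metric $\widehat g$ of constant curvature $\pm1$
and $(E,\nabla)$ is locally isomorphic to $(TM,\widehat g)$ with its
Levi-Civita connection.
\end{theorem}

At a point $x$, the curvature is a four-form on the $4m$-dimensional
space $T_xM\oplus E_x$, and the Euler integrand is a multiple of its
$m$th exterior power. Both lower bounds therefore follow from an
inequality of Hadamard type.

\begin{theorem}\label{thm:fourform}
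Every $\alpha\in\Lambda^4\mathbb R^{4m}$ satisfies
\begin{equation}\label{eq:fourform}
 |\alpha^m|\leq\frac{(2m)!}{2^m}\binom{2m}{2}^{-m/2}|\alpha|^m.
\end{equation}
Equality holds for the square of the standard symplectic form.
\end{theorem}

The closest algebraic results that we know are the following. When the
curvature operator is diagonal in a basis $e_i\wedge e_j$, the Euler
integrand is the hafnian of the sectional curvatures. The required
bound is then an inequality of Roos (see \cite{Roo19}), related to the
permanent inequality of Carlen--Lieb--Loss (see \cite{CLL06}). Yang
found the sharp bound for multiplication by a two-form, in the language
of fermionic density matrices, and conjectured that pairing states
remain extremal in higher degrees (see \cite{Yan62,Yan63}). Norms of
exterior products are also studied in \cite{IKKS04}. We do not prove
Yang's conjecture. We need only the case of a four-form whose
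contractions with an orthonormal basis are orthogonal and of equal
length.

The reduction to that case is the minimal vector argument of
Kempf--Ness (see \cite{KN79}). We then expand the norm of an exterior
product in contractions, as Sasaki did (see \cite{Sas65}), and
constrain these contractions by Kulkarni's decomposition of double
forms (see \cite{Kul72}). As in the linear programming method of
Delsarte (see \cite{Del73}), a positive combination of the constraints
gives the sharp constant.

Section~\ref{sec:contractions} establishes the identities for
contractions, and Section~\ref{sec:fourforms} deduces
Theorem~\ref{thm:fourform} from them. Section~\ref{sec:pfaffian}
gives the pointwise bound for the Euler integrand, and
Section~\ref{sec:equality} identifies the curvature operators that
attain it. The global statements are proved in
Section~\ref{sec:global}.

\section{Contractions of exterior forms}\label{sec:contractions}

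Let $W$ be a Euclidean space of dimension $D$ with orthonormal basis
$e_1,\dots,e_D$, and write $\Lambda^p=\Lambda^pW$. The monomials
$e_K$, for $K\subset\{1,\dots,D\}$, form an orthonormal basis of the
exterior algebra $\Lambda W$. Let $\varepsilon_i$ and $\varepsilon_K$
denote left multiplication by $e_i$ and $e_K$, and let $\iota_i$ and
$\iota_K$ be their adjoints. Then
\begin{equation}\label{eq:car}
 \iota_i\varepsilon_j+\varepsilon_j\iota_i=\delta_{ij},\qquad
 \sum_i\varepsilon_i\iota_i=p\quad\text{on }\Lambda^p.
\end{equation}

On the ordinary tensor product $\Lambda W\otimes\Lambda W$, define
\[
 L=\sum_i\iota_i\otimes\iota_i,\qquad
 L^*=\sum_i\varepsilon_i\otimes\varepsilon_i.
\]
Substituting the first relation of \eqref{eq:car} in both factors of
$LL^*$ gives
\begin{equation}\label{eq:commutator}
 LL^*-L^*L=D-p-q\qquad\text{on }\Lambda^p\otimes\Lambda^q.
\end{equation}
The operators $\iota_i\otimes\iota_i$ commute and have square zero, so
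$L^l=l!\sum_{|K|=l}\iota_K\otimes\iota_K$. For $\alpha\in\Lambda^p$ and
$\beta\in\Lambda^q$, put
\[
 I_l(\alpha,\beta)
 =\Bigl|\sum_{|K|=l}\iota_K\alpha\otimes\iota_K\beta\Bigr|^2
 =\frac{|L^l(\alpha\otimes\beta)|^2}{(l!)^2}.
\]
These numbers determine the norm of the exterior product.

\begin{lemma}\label{lem:expansion}
For $\alpha\in\Lambda^p$ and $\beta\in\Lambda^q$,
\begin{align}
 |\alpha\wedge\beta|^2&=\sum_{l\geq0}(-1)^lI_l(\alpha,\beta),
 \label{eq:expansion}\\
 \sum_i|(\iota_i\alpha)\wedge\beta|^2
 &=\sum_{l\geq0}(-1)^l(p-l)I_l(\alpha,\beta).
 \label{eq:expansion-contracted}
\end{align}
\end{lemma}

\begin{proof}
Associate with $\alpha$ the alternating tensor
$\alpha_{i_1\dots i_p}=\ip{\alpha}{e_{i_1}\wedge\dots\wedge e_{i_p}}$,
whose squared norm is $p!\,|\alpha|^2$. Let $T$ be the tensor product
of the tensors associated with $\alpha$ and $\beta$. The tensor
associated with $\alpha\wedge\beta$ is
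$(p!\,q!)^{-1}\sum_\tau(\sgn\tau)\,\tau T$, where $\tau$ runs over the
permutations of the $p+q$ slots. Hence
\[
 |\alpha\wedge\beta|^2
 =\frac1{(p!\,q!)^2}\sum_\tau(\sgn\tau)\ip{\tau T}{T}.
\]
There are $\binom pl\binom ql\,p!\,q!$ permutations that move exactly
$l$ of the first $p$ slots into the last $q$. Up to permutations within
the two groups of slots, each of them is a product of $l$
transpositions exchanging slots of different groups. Since $T$ is
alternating in each group, each of them contributes
\[
 (-1)^l\sum_{B,C}\Bigl(\sum_A\alpha_{AB}\beta_{AC}\Bigr)^2
 =(-1)^l(l!)^2(p-l)!\,(q-l)!\,I_l(\alpha,\beta).
\]
Here $A,B,C$ run over ordered tuples of lengths $l$, $p-l$, and $q-l$.
The factorials cancel, and \eqref{eq:expansion} follows.

The first factor of $L^l(\alpha\otimes\beta)$ has degree $p-l$. By
\eqref{eq:car},
$\sum_iI_l(\iota_i\alpha,\beta)=(p-l)I_l(\alpha,\beta)$. Applying
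\eqref{eq:expansion} to each $\iota_i\alpha$ and summing proves
\eqref{eq:expansion-contracted}.
\end{proof}

For the rest of this section, let $\alpha\in\Lambda^4$ and
$\beta\in\Lambda^q$, where
\[
 q\geq4,\qquad r:=D-q-4\geq0,
\]
and abbreviate $I_l=I_l(\alpha,\beta)$. Every bidegree is the
orthogonal sum of the kernel of $L$ and the image of $L^*$. By
iteration,
\begin{equation}\label{eq:decomposition}
 \alpha\otimes\beta=\sum_{i=0}^4x_i,\qquad x_i=(L^*)^iy_i,\qquad
 y_i\in\Lambda^{4-i}\otimes\Lambda^{q-i},\qquad Ly_i=0.
\end{equation}
Induction on $t$, using \eqref{eq:commutator}, gives
\begin{equation}\label{eq:ladder}
 L(L^*)^ty_i=t(r+2i-t+1)(L^*)^{t-1}y_i.
\end{equation}
The norms of $x_1$ and $x_3$ supply two linear inequalities among the
numbers $I_l$.

\begin{lemma}\label{lem:constraints}
Define
\begin{align*}
 B_1&=(r+4)I_1-4I_2+\frac{18}{r+5}I_3-\frac{96}{(r+5)(r+6)}I_4,\\
 B_3&=(r+8)I_3-16I_4.
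\end{align*}
Then
\[
 B_1=(r+2)(r+4)|x_1|^2,\qquad B_3=(r+8)\binom{r+6}{3}|x_3|^2.
\]
In particular, $B_1\geq0$ and $B_3\geq0$.
\end{lemma}

\begin{proof}
We have $L^lx_i=0$ for $l>i$. For $l\leq i$, equation
\eqref{eq:ladder} shows that $L^lx_i$ lies in the eigenspace of $L^*L$
with eigenvalue $(i-l)(r+i+l+1)$. For fixed $l$ these eigenvalues are
distinct, so the vectors $L^lx_i$ are mutually orthogonal. Moreover,
\[
 |L^{l+1}x_i|^2=(i-l)(r+i+l+1)|L^lx_i|^2.
\]
It follows that
\[
 I_l=\sum_{i=l}^4\binom il\binom{r+i+l}{l}|x_i|^2.
\]
Thus the coefficient of $|x_3|^2$ in $B_3$ is $(r+8)\binom{r+6}3$, and
that of $|x_4|^2$ is $4(r+8)\binom{r+7}3-16\binom{r+8}4=0$. The
coefficients of $|x_i|^2$ in $B_1$ are
\begin{align*}
 i=1:\quad&(r+4)(r+2),\\
 i=2:\quad&2(r+4)(r+3)-2(r+4)(r+3),\\
 i=3:\quad&3(r+4)\bigl[(r+4)-2(r+5)+(r+6)\bigr],\\
 i=4:\quad&4\bigl[(r+4)(r+5)-3(r+5)(r+6)\\
 &\qquad+3(r+6)(r+7)-(r+7)(r+8)\bigr].
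\end{align*}
The last bracket is a third difference of a quadratic polynomial.
Hence only the first coefficient is nonzero.
\end{proof}

\section{Powers of a four-form}\label{sec:fourforms}

Call $\alpha\in\Lambda^4$ \emph{balanced} if
\[
 \ip{\iota_i\alpha}{\iota_j\alpha}=\frac4D\,|\alpha|^2\delta_{ij}
 \qquad\text{for all }i,j.
\]
We first bound multiplication by a balanced form. We then show that
an extremal form for \eqref{eq:fourform} is balanced.

\begin{proposition}\label{prop:step}
Let $\alpha\in\Lambda^4$ be balanced, and let $\beta\in\Lambda^q$,
where $q\geq4$ and $r=D-q-4\geq2$. Then
\begin{equation}\label{eq:step}
 |\alpha\wedge\beta|^2\leq
 \frac{(q+2)(q+4)(r+2)(r+4)}{8D(D-2)}\,|\alpha|^2|\beta|^2.
\end{equation}
If equality holds, then $x_1=x_3=0$ in \eqref{eq:decomposition}.
\end{proposition}

\begin{proof}
We may assume that $|\alpha|=|\beta|=1$. Put $\psi=\alpha\wedge\beta$
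and $J=\sum_i|(\iota_i\alpha)\wedge\beta|^2$. By
Lemma~\ref{lem:expansion},
\[
 |\psi|^2=1-I_1+I_2-I_3+I_4,\qquad J=4-3I_1+2I_2-I_3.
\]
These formulas and the definitions of $B_1$ and $B_3$ give the
identity
\begin{equation}\label{eq:key}
 \boxed{
 16|\psi|^2+(r-2)J+\frac{r+6}{2}B_1+\frac{r+2}{r+5}B_3
 =4(r+2)+\frac{(r+2)^2}{2}I_1.}
\end{equation}
Indeed, the constant term on the left is $16+4(r-2)$, and the
remaining coefficients are
\begin{align*}
 I_1:\quad&-16-3(r-2)+\tfrac12(r+6)(r+4)=\tfrac12(r+2)^2,\\
 I_2:\quad&16+2(r-2)-2(r+6)=0,\\
 I_3:\quad&-(r+14)+\frac{9(r+6)+(r+2)(r+8)}{r+5}=0,\\
 I_4:\quad&16-\frac{48+16(r+2)}{r+5}=0.
\end{align*}

Since $\alpha$ is balanced,
\[
 I_1=\sum_{i,j}\ip{\iota_i\alpha}{\iota_j\alpha}
       \ip{\iota_i\beta}{\iota_j\beta}=\frac{4q}{D}.
\]
Using $2D+q(r+2)=(q+2)(r+4)$, we find that the right-hand side of
\eqref{eq:key} is $2(q+2)(r+2)(r+4)/D$.

To bound $J$ from below, apply \eqref{eq:car} and the Cauchy--Schwarz
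inequality:
\[
 4|\psi|^2=\sum_i\ip{(\iota_i\alpha)\wedge\beta}{\iota_i\psi}
 \leq J^{1/2}(q+4)^{1/2}|\psi|.
\]
Thus $J\geq16|\psi|^2/(q+4)$. Because $r\geq2$ and $q+r+2=D-2$,
identity \eqref{eq:key} now yields
\[
 \frac{16(D-2)}{q+4}|\psi|^2+\frac{r+6}{2}B_1+\frac{r+2}{r+5}B_3
 \leq\frac{2(q+2)(r+2)(r+4)}{D}.
\]
Both assertions follow from Lemma~\ref{lem:constraints}.
\end{proof}

\begin{lemma}\label{lem:balanced}
Let $D=4m$. Every maximizer of $|\alpha^m|$ on the unit sphere of
$\Lambda^4$ is balanced.
\end{lemma}

\begin{proof}
The maximum is positive, and the top-degree form $\alpha^m$ is
unchanged when $\mathrm{SL}(W)$ acts on $\alpha$. A maximizer therefore
has least norm in its orbit. A trace-free matrix $X$ acts
infinitesimally by $\sum X_{ij}\varepsilon_i\iota_j$, so
differentiation of the squared norm gives
\[
 \sum_{i,j}X_{ij}\ip{\iota_i\alpha}{\iota_j\alpha}=0.
\]
Hence the matrix $\ip{\iota_i\alpha}{\iota_j\alpha}$ is scalar. Its
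trace is $4$ by \eqref{eq:car}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourform}]
By homogeneity and compactness, it suffices to consider a maximizer
$\alpha$ on the unit sphere. It is balanced by
Lemma~\ref{lem:balanced}. We claim that, for $0\leq k\leq m-1$,
\begin{equation}\label{eq:chain}
 \begin{gathered}
 |\alpha^{k+1}|^2\leq a_k|\alpha^k|^2,\\
 a_k=\frac{(2k+1)(2k+2)(2m-2k-1)(2m-2k)}{4N}.
 \end{gathered}
\end{equation}
For $1\leq k\leq m-2$, this is \eqref{eq:step} with $\beta=\alpha^k$,
$q=4k$, and $r=4(m-k-1)\geq4$, since $8D(D-2)=64N$. At the two ends we
have $a_0=a_{m-1}=1$. The case $k=0$ is trivial, and the case $k=m-1$
follows from $|\alpha^m|=|\ip{\alpha}{*\alpha^{m-1}}|$. Multiplying
the inequalities \eqref{eq:chain} gives
\[
 |\alpha^m|^2\leq\prod_{k=0}^{m-1}a_k=\frac{((2m)!)^2}{(4N)^m},
\]
which is \eqref{eq:fourform}.

If $\omega=\sum_{i=1}^{2m}e_{2i-1}\wedge e_{2i}$ and
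$\alpha=\omega^2/2$, then $|\alpha|^2=N$ and $|\alpha^m|=(2m)!/2^m$.
Thus the constant is attained.
\end{proof}

The same proof gives the information about extremal forms that we
need below.

\begin{corollary}\label{cor:extremal}
Let $m\geq3$, and suppose that $\alpha\ne0$ attains equality in
\eqref{eq:fourform}. There are $z\in\Lambda^2\otimes\Lambda^2$ and
$c\in\mathbb R$ such that
\begin{equation}\label{eq:extremal}
 L(\alpha\otimes\alpha)=L^*z,\qquad
 L^2(\alpha\otimes\alpha)=(D-4)z+c\,(L^*)^2(1\otimes1).
\end{equation}
\end{corollary}

\begin{proof}
After scaling, $\alpha$ is a maximizer on the unit sphere, and every
inequality in \eqref{eq:chain} is an equality. The step $k=1$ is an
instance of Proposition~\ref{prop:step}, with $\beta=\alpha$ and
$r=D-8$. Hence
\[
 \alpha\otimes\alpha=y_0+(L^*)^2y_2+(L^*)^4y_4,
\]
where $y_4$ is a multiple of $1\otimes1$. Put
$z=2(r+3)y_2+4(r+5)(L^*)^2y_4$. The first identity follows from
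\eqref{eq:ladder}. So does the second, since $LL^*y_2=(r+4)y_2$ and
$L(L^*)^3y_4$ is a multiple of $(L^*)^2y_4$.
\end{proof}

\section{The Pfaffian inequality}\label{sec:pfaffian}

Let $V$ and $E$ be oriented Euclidean spaces of dimension $n=2m$, with
positive orthonormal bases $\{e_i\}$ and $\{f_a\}$. We identify each
space with its dual. For a linear map
$F\colon\Lambda^2V\to\Lambda^2E$, put
\[
 \Omega_{ab}=F^*(f_a\wedge f_b)\in\Lambda^2V.
\]
The Pfaffian of the skew matrix $(\Omega_{ab})$ is an $n$-form on $V$,
which we write as $\Pf(F)\,e_1\wedge\dots\wedge e_n$. If
$\Omega_{ab}=e_a\wedge e_b$, each of the $(n-1)!!$ terms of the
Pfaffian is the volume form, so $\Pf(F)=(n-1)!!$.

\begin{proposition}\label{prop:pfaffian}
Every linear map $F\colon\Lambda^2V\to\Lambda^2E$ satisfies
\begin{equation}\label{eq:pfaffian}
 \boxed{|\Pf(F)|\leq(n-1)!!\,N^{-m/2}|F|^m.}
\end{equation}
Equality holds if $F=\pm\Lambda^2A$, where $A\colon V\to E$ is a
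multiple of an isometry.
\end{proposition}

\begin{proof}
On $W=V\oplus E$, consider the four-form
\[
 \alpha_F=\sum_{a<b}\Omega_{ab}\wedge f_a\wedge f_b.
\]
Then $|\alpha_F|=|F|$. Forms of even degree commute, so the definition
of the Pfaffian gives
\begin{equation}\label{eq:power}
 \alpha_F^m=m!\,\Pf(F)\,
 e_1\wedge\dots\wedge e_n\wedge f_1\wedge\dots\wedge f_n.
\end{equation}
Since $(2m)!/(2^mm!)=(n-1)!!$, inequality \eqref{eq:pfaffian} is
\eqref{eq:fourform} for $\alpha_F$. If $A$ is $\lambda$ times an
isometry and $F=\pm\Lambda^2A$, then $|F|=\lambda^2N^{1/2}$ and
$|\Pf(F)|=(n-1)!!\,\lambda^n$.
\end{proof}

\section{The equality case}\label{sec:equality}

In dimension four, every Einstein curvature operator attains equality
in \eqref{eq:pfaffian}. From dimension six on, the examples in
Proposition~\ref{prop:pfaffian} are the only ones.

\begin{proposition}\label{prop:equality}
Let $n\geq6$, and suppose that $F\ne0$ attains equality in
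\eqref{eq:pfaffian}. Then
\[
 F=\epsilon\lambda^2\Lambda^2P,
\]
where $\epsilon=\pm1$, $\lambda>0$, and $P\colon V\to E$ is an
isometry. The numbers $\epsilon$ and $\lambda$ are unique, and $P$ is
unique up to sign.
\end{proposition}

\begin{proof}
We first show that $F^*F$ is scalar. The form $\alpha=\alpha_F$
satisfies \eqref{eq:extremal}. Let $\pi$ be the orthogonal projection
of $\Lambda W\otimes\Lambda W$ onto $\Lambda V\otimes\Lambda V$, and
let $L_V$ be the operator $L$ of the space $V$. Then
$\pi L^*=L_V^*\pi$. Every monomial in a single contraction of $\alpha$
contains some $f_a$, so
\[
 L_V^*\pi z=\pi L(\alpha\otimes\alpha)=0.
\]
By \eqref{eq:commutator} for $V$, we have
$|L_V^*\pi z|^2=|L_V\pi z|^2+(n-4)|\pi z|^2$. Hence $\pi z=0$.
Applying $\pi$ to the second identity in \eqref{eq:extremal} now gives
\[
 \sum_{a<b}\Omega_{ab}\otimes\Omega_{ab}
 =c\sum_{i<j}(e_i\wedge e_j)\otimes(e_i\wedge e_j).
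\]
The left-hand side represents $F^*F$. Therefore $F=\lambda^2O$, where
$\lambda>0$ and $O\colon\Lambda^2V\to\Lambda^2E$ is an isometry with
$|\Pf(O)|=(n-1)!!$.

Next we show that $O$ preserves decomposable bivectors. Let
$\mathcal P_V\in(\Lambda^2V)^{\otimes m}$ represent the multilinear
form $*(\xi_1\wedge\dots\wedge\xi_m)$, and define $\mathcal P_E$ in the
same way. Both tensors have squared norm $(2m)!/2^m=m!\,(n-1)!!$.
Expanding \eqref{eq:power} gives
\[
 m!\,\Pf(O)=\ip{O^{\otimes m}\mathcal P_V}{\mathcal P_E}.
\]
This is an equality case of the Cauchy--Schwarz inequality, so
$O^{\otimes m}\mathcal P_V=\pm\mathcal P_E$. Equivalently,
\[
 *(O\xi_1\wedge\dots\wedge O\xi_m)=\pm*(\xi_1\wedge\dots\wedge\xi_m)
 \qquad(\xi_1,\dots,\xi_m\in\Lambda^2V).
\]
Take $\xi_1=\xi_2=\xi$. Products of $m-2$ bivectors span
$\Lambda^{n-4}E$, so $\xi\wedge\xi=0$ implies $O\xi\wedge O\xi=0$.
These equations characterize decomposability.

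A family of two-planes that meet pairwise in lines either has a common
line or lies in a three-dimensional space. Thus a linear space of
decomposable bivectors of dimension $n-1>3$ has the form $u\wedge E$.
Choose unit vectors $u_i$ with $O(e_i\wedge V)=u_i\wedge E$. For unit
vectors $u$ and $u'$, the product of the orthogonal projections onto
$u\wedge E$ and $u'\wedge E$ has trace $1+(n-2)\ip u{u'}^2$. The
isometry $O$ preserves such traces, so the $u_i$ are orthonormal.
Intersecting $u_i\wedge E$ with $u_j\wedge E$ shows that
\[
 O(e_i\wedge e_j)=s_{ij}\,u_i\wedge u_j,\qquad s_{ij}=s_{ji}=\pm1.
\]
Change the signs of $u_2,\dots,u_n$ so that $s_{1j}=1$ for all $j>1$.
For distinct $j,k,l>1$, the image of $(e_1+e_j)\wedge(e_k+e_l)$ is
decomposable, which forces $s_{jk}=s_{jl}$. Hence all $s_{jk}$ with
$j,k>1$ have a common value $\epsilon$. After replacing $u_1$ by
$\epsilon u_1$, we obtain $O=\epsilon\Lambda^2P$ with $Pe_i=u_i$.

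Finally, let $Q$ be an orthogonal map of $V$ with $\Lambda^2Q=\pm\Id$.
It preserves every two-plane and hence every line. Thus $Q=\pm\Id$ and
$\Lambda^2Q=\Id$, which proves the uniqueness statements.
\end{proof}

\section{Metric connections and constant curvature}\label{sec:global}

We now integrate \eqref{eq:pfaffian}. In the equality case, the second
Bianchi identity turns the pointwise description of the curvature into
a metric of constant curvature.

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
The Gauss--Bonnet--Chern formula for metric connections (see
\cite[Appendix~C]{MS74}) states that
\[
 e(E)=(2\pi)^{-m}\int_M\Pf(F_\nabla)\,dV_g.
\]
For the unit sphere it reads $2(2\pi)^m=(n-1)!!\,\sigma_n$. Together
with \eqref{eq:pfaffian}, this proves \eqref{eq:bundle}. A connection
of the kind described in the theorem attains equality in
\eqref{eq:pfaffian} at every point. Its Pfaffian never vanishes and so
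has constant sign. Hence it attains equality in \eqref{eq:bundle}.

Conversely, suppose that $n\geq6$, $e(E)\ne0$, and equality holds in
\eqref{eq:bundle}. Then \eqref{eq:pfaffian} is an equality everywhere.
Let $U$ be a component of the nonempty open set $\{F_\nabla\ne0\}$.
By Proposition~\ref{prop:equality},
\begin{equation}\label{eq:curvature-form}
 F_\nabla=\epsilon\lambda^2\Lambda^2P\quad\text{on }U,\qquad
 \lambda^2=N^{-1/2}|F_\nabla|.
\end{equation}
The homomorphism $(\epsilon,P)\mapsto\epsilon\Lambda^2P$ is a double
covering of a closed subgroup of $\mathrm O(N)$ by
$\{\pm1\}\times\mathrm O(n)$. Thus $\epsilon$ is constant on $U$, and
$P$ can be chosen smoothly near each point of $U$.

In a local orthonormal frame of $E$, let $\omega_{ab}$ be the
connection forms, and let $\theta^a$ be the components of the
$E$-valued one-form $\lambda P$. The $\theta^a$ form an orthonormal
coframe for $\widehat g=\lambda^2g$, and the curvature forms are
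$\Omega_{ab}=\epsilon\,\theta^a\wedge\theta^b$. Put
$T^a=d\theta^a+\sum_b\omega_{ab}\wedge\theta^b$. The Bianchi identity
becomes
\begin{equation}\label{eq:bianchi}
 T^a\wedge\theta^b=\theta^a\wedge T^b\qquad\text{for all }a,b.
\end{equation}
Multiplying by $\theta^a$, we see that the three-form
$T^a\wedge\theta^a$ has zero product with every $\theta^b$. It
vanishes because $n>3$. Hence $T^a=\tau^a\wedge\theta^a$ for a
one-form $\tau^a=\sum_{c\ne a}\tau^a_c\theta^c$. Equation
\eqref{eq:bianchi} now says that $\tau^a_c=-\tau^b_c$ whenever $a,b,c$
are distinct. Applying this to the three pairs among three indices
different from $c$ gives $\tau^a_c=0$. Thus $T^a=0$, and $\lambda P$
identifies $\nabla$ with the Levi-Civita connection of $\widehat g$.
In particular, $\widehat g$ has constant curvature $\epsilon$ on $U$.

It remains to prove that $U=M$. Put $v=1/\lambda$, and let $S$ be the
Schouten tensor of $g$. The Schouten tensor of $\widehat g=v^{-2}g$ is
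$\epsilon\widehat g/2$, so its conformal transformation law gives
\[
 \Hess_gv=\rho g-vS,\qquad \rho=\frac{|dv|^2+\epsilon}{2v}.
\]
Differentiating $2v\rho=|dv|^2+\epsilon$ yields
$d\rho=-S(\operatorname{grad}v,\cdot)$. Along a unit-speed
$g$-geodesic in $U$, the triple $(v,dv,\rho)$ therefore solves a linear
system whose coefficients are bounded in terms of $\max_M|S|$. Hence
$v$ is bounded on each such geodesic of finite length. If $U\ne M$, a
shortest geodesic from a point of $U$ to $M\setminus U$ ends at a zero
of $F_\nabla$, where $v\to\infty$. This contradiction shows that
$U=M$.
\end{proof}

For the tangent bundle, the scalar curvature equation forces the
conformal factor to be constant.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both sides of \eqref{eq:main} double on a two-sheeted cover, so we may
assume that $M$ is oriented. The inequality is then \eqref{eq:bundle}
for the Levi-Civita connection on $E=TM$. For a metric of constant
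curvature, $\Pf(R_g)$ is constant and \eqref{eq:pfaffian} is an
equality. Hence \eqref{eq:main} is an equality as well.

Suppose that $n\geq6$ and equality holds. If $\chi(M)=0$, then $g$ is
flat. Otherwise \eqref{eq:curvature-form} holds on all of $M$, and
$\lambda^2g$ has constant curvature $\epsilon$. Write
$R_g=\epsilon\lambda^2O$, where $O$ is a smooth field of orthogonal
maps of $\Lambda^2TM$. Then $\Sc_g=2\epsilon\lambda^2\tr O$. The
conformal change of scalar curvature, with $u=\lambda^{(n-2)/2}$, gives
\[
 \frac{4(n-1)}{n-2}\Delta_gu
 =\bigl(\epsilon n(n-1)\lambda^2-\Sc_g\bigr)u
 =2\epsilon\lambda^2u\,(N-\tr O).
\]
The left-hand side has integral zero, while $\tr O\leq N$, with
equality only for $O=\Id$. Hence $O=\Id$ everywhere and $u$ is
harmonic. Thus $\lambda$ is constant and $R_g=\epsilon\lambda^2\Id$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spaceform}]
Let $V_0$ be the common volume. H\"older's inequality and
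Theorem~\ref{thm:main} give
\[
 \|R_g\|_{L^p(g)}\geq V_0^{\frac1p-\frac2n}\cR(g)^{\frac2n}
 \geq V_0^{\frac1p-\frac2n}\cR(g_0)^{\frac2n}
 =\|R_{g_0}\|_{L^p(g_0)},
\]
where the last step uses that $|R_{g_0}|$ is constant. If the two
norms agree, then $g$ attains equality in \eqref{eq:main}, and so it
has constant curvature.
\end{proof}

\end{document}
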